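\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dbar}{\bar\partial}

\title{K\"ahler-Einstein metrics on weakly pseudoconvex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K\"ahler-Einstein, pseudoconvex, Stein manifold, completeness}
\subjclass{Primary 32Q20, Secondary 32W20, 53C23}

\begin{document}

\begin{abstract}
We prove that a complex manifold with a smooth plurisubharmonic exhaustion
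function has a complete K\"ahler-Einstein metric of negative scalar curvature
exactly when it has a Hermitian metric, complete or not, whose Chern-Ricci
curvature is bounded above by a negative constant. No boundary regularity and
no other curvature bound is assumed. This extends theorems of Cheng-Yau,
Mok-Yau and van Coevering.

In particular, a relatively compact weakly pseudoconvex domain has such a metric
whenever the canonical bundle is positive near its closure. We also confirm a
conjecture of van Coevering on strictly pseudoconvex domains, and determine the
smooth affine varieties that carry such a metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The existence theory for complete K\"ahler-Einstein metrics on open manifolds
begins with S.~Y.~Cheng and S.-T.~Yau~\cite{CY}. They solved the problem for
smoothly bounded pseudoconvex domains in $\C^n$, and they obtained
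K\"ahler-Einstein metrics on more general domains as limits along an exhaustion.
The difficulty with such a limit is to show that it is complete. N.~Mok and
Yau~\cite{MY} did this for all bounded domains of holomorphy, in $\C^n$ or in a
Stein manifold. For an arbitrary ambient manifold, C.~van Coevering~\cite{vC}
proved that a strictly pseudoconvex domain has a complete K\"ahler-Einstein
metric of negative scalar curvature if and only if its canonical bundle is
positive.

In this article we dispense with strict pseudoconvexity, and with the boundary
itself. A complex manifold is \emph{weakly pseudoconvex} if it has a smooth
plurisubharmonic exhaustion function. Examples are Stein manifolds, strictly
pseudoconvex domains and, more generally, holomorphically convex manifolds.

\begin{thm}\label{thm:main}
Let $M$ be a connected weakly pseudoconvex complex manifold of dimension $n$.
The following are equivalent.
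\begin{enumerate}
\item[(i)] $M$ has a complete K\"ahler-Einstein metric of negative scalar
curvature.
\item[(ii)] $M$ has a Hermitian metric $\alpha$, not necessarily complete, whose
Chern-Ricci form satisfies $\Ric(\alpha)\leq-\alpha$.
\item[(iii)] $M$ has a smooth volume form $\Omega$ such that
$\theta=-\Ric(\Omega)$ is positive and $\theta^n\geq\Omega$.
\end{enumerate}
The metric in {\rm(i)} is unique up to scale.
\end{thm}

For compact $M$ this is the theorem of Aubin and Yau~\cite{Au,Y1}. The first half
of (iii) says that $\K_M$ is positive. The second half cannot be omitted, as
$\C^n$ shows. On a relatively compact set, however, it is achieved by
multiplying $\Omega$ by a small constant. Hence we have the following.

\begin{cor}\label{cor:domain}
Let $M$ be a relatively compact domain in a complex manifold $M'$, and suppose
that $\K_{M'}$ is positive near $\overline M$. If $M$ is weakly pseudoconvex,
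then it has a complete K\"ahler-Einstein metric of negative scalar curvature.
\end{cor}

Here $\partial M$ need not be smooth. In contrast with the case of a Stein
ambient manifold, it is not enough for $M$ to be locally pseudoconvex; see
Section~\ref{sec:counter}.

It was conjectured in~\cite[\S3.5]{vC} that for a strictly pseudoconvex domain
a K\"ahler form in $-c_1(M)$ suffices. Standard ampleness criteria give a little
more, and the following statement contains the main theorem of~\cite{vC}.

\begin{cor}\label{cor:strict}
For a strictly pseudoconvex domain $M\Subset M'$ the following are equivalent:
{\rm(a)} $M$ has a complete K\"ahler-Einstein metric of negative scalar
curvature; {\rm(b)} $-c_1(M)$ contains a K\"ahler form; {\rm(c)}
$\K_M^{\dim Y}\cdot Y>0$ for every compact irreducible analytic set $Y\subset M$
of positive dimension.
\end{cor}

For affine varieties the criterion becomes algebraic. Let $\mathbf B_+$ denote
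the augmented base locus.

\begin{cor}\label{cor:affine}
Let $X$ be a projective manifold and $D$ a simple normal crossing divisor such
that $M=X\setminus D$ is affine, or merely weakly pseudoconvex. Then $M$ has a
complete K\"ahler-Einstein metric of negative scalar curvature if and only if
$\mathbf B_+(K_X+D)\subset D$.
\end{cor}

Existence here is due to R.~Kobayashi~\cite{Ko} when $K_X+D$ is ample, and to
D.~Wu~\cite{Wu} under weaker positivity conditions along $D$. For $K_X+D$ nef,
big and ample modulo $D$, Tian and Yau~\cite{TY} constructed an ``almost
complete'' metric; see also~\cite{DV}. These results do not assume
pseudoconvexity. Corollary~\ref{cor:affine} assumes it, but needs no nefness and
gives completeness.

The other general existence theorems known to us start from a complete metric
with controlled curvature. Cheng and Yau~\cite{CY} require $\Ric\leq-1$ and
bounded geometry, and H.~Yin~\cite{Yin} requires $\Ric\leq-1$ and bounded
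curvature. Huang, Lee and Tam~\cite{HLT} allow unbounded curvature, but require a
lower bound on the bisectional curvature and an exhaustion function with bounded
gradient and complex Hessian. Wu and Yau~\cite{WY} treat negatively pinched
holomorphic sectional curvature. On Stein manifolds M.-C.~Lee~\cite{Lee} needs
only a complete K\"ahler metric whose holomorphic sectional curvature has a
negative upper bound; in Section~\ref{sec:stein} we remove the completeness from
his hypothesis. As far as we know, Theorem~\ref{thm:main} is new even for Stein
manifolds, and even if the metric in (ii) is complete and K\"ahler.

The proof has two parts. In Section~\ref{sec:metric} we construct a complete
K\"ahler-Einstein metric on every sublevel set of the exhaustion function, and
show that these metrics converge smoothly on compact subsets of $M$. In
Section~\ref{sec:complete} we identify $M$ with their pointed Gromov-Hausdorff
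limit $Z$, which is complete. The main point is that a square integrable
pluricanonical form on $M$ is uniformly controlled in all the approximating
metrics. Since these forms do not change along the sequence, they force every
smooth point of $Z$ to lie in $M$. Pseudoconvexity then excludes singular points.

The exhaustion and the monotonicity of volume forms come from~\cite{CY}.
Lemma~\ref{lem:peak} is the construction of Donaldson and Sun~\cite{DS1,DS2},
which we repeat because their statements concern compact manifolds. That method
was applied to degenerations of compact negative K\"ahler-Einstein manifolds
in~\cite{SSW}. The slicing in Proposition~\ref{prop:sing} is modeled on
B.~Shiffman's removal of singularities~\cite{Sh}.

\section{Background}

Manifolds are connected and have dimension $n\geq2$; for $n=1$ the theorem
follows from uniformization and the Ahlfors lemma. We write
$dd^c=\sqrt{-1}\partial\dbar$ and $\Ric(\Omega)=-dd^c\log\Omega$. From now on
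\emph{K\"ahler-Einstein} means $\Ric(\omega)=-\omega$. The operator
$\Delta=\tr_\omega dd^c$ is half the Riemannian Laplacian, and
$|\partial f|^2=\frac12|\nabla f|^2$ for real $f$. Differential inequalities for
distance functions are meant in the barrier sense, in which the maximum
principle applies by Calabi's trick.

\begin{defn}
A volume form is a \emph{subsolution} if it satisfies condition {\rm(iii)} of
Theorem~\ref{thm:main}.
\end{defn}

The volume form of any K\"ahler-Einstein metric is a subsolution. We use the
Schwarz lemma for volume forms as follows.

\begin{lem}[\cite{Y2}, {\cite[\S1]{MY}}]\label{lem:schwarz}
If $\omega$ is a complete K\"ahler-Einstein metric on $X$ and $\Omega$ is a
subsolution on $X$, then $\Omega\leq\omega^n$. In particular $\omega$ is unique.
\end{lem}

The next result is a special case of a theorem of B.~Guan and Q.~Li.

\begin{thm}[{\cite[Theorem 1.1]{GL}}]\label{thm:dirichlet}
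Let $\overline X$ be a compact complex manifold with smooth nonempty boundary,
$\alpha$ a K\"ahler form and $\Omega$ a volume form on $\overline X$ with
$\alpha^n\geq\Omega$. Then there is $u\in C^\infty(\overline X)$ with
$\alpha+dd^cu>0$, $(\alpha+dd^cu)^n=e^u\Omega$ and $u|_{\partial X}=0$.
\end{thm}

If solutions of a fixed equation $(\alpha+dd^cu)^n=e^u\Omega$ are locally
uniformly bounded and their metrics are locally uniformly equivalent to $\alpha$,
then they are bounded in $C^\infty_{loc}$. This follows from the complex
Evans-Krylov estimate~\cite{Wang} and Schauder theory.

A volume form $\mu$ on $M$ defines a norm $|\cdot|_\mu$ on $\K_M^m$. Let
$H_m(M,\mu)$ be the space of holomorphic sections with
$\|s\|_\mu^2=\int|s|_\mu^2\,\mu<\infty$. The integrand is proportional to
$\mu^{1-m}$, so
\begin{equation}\label{eq:normmono}
\mu\leq\mu'\quad\Longrightarrow\quad\|s\|_{\mu'}\leq\|s\|_\mu .
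\end{equation}

\begin{thm}[{\cite[\S5]{De}}]\label{thm:L2}
Let $M$ be weakly pseudoconvex and $\alpha=-\Ric(\mu)>0$. Let $\phi$ be
quasi-plurisubharmonic with $(m-1)\alpha+dd^c\phi\geq b\alpha$, $b>0$. If $\beta$
is a $\dbar$-closed $\K_M^m$-valued $(0,1)$-form, there is a solution of
$\dbar v=\beta$ with
\[
\int_M|v|_\mu^2e^{-\phi}\mu\leq\frac1b\int_M|\beta|^2_{\alpha,\mu}e^{-\phi}\mu,
\]
provided the right side is finite.
\end{thm}

\begin{lem}\label{lem:jets}
Let $\mu$ be a volume form on $X$ with $-\Ric(\mu)>0$, let $M\subset X$ be a
weakly pseudoconvex domain, and let $z$ be coordinates centered at $p\in X$.
There is a constant $C$ with the following property. For $k\geq1$, $m\geq Ck$ and
any polynomial $P(z)$, there is $s\in H_m(M,\mu)$ such that
$|s-P\,dz^m|^2|z|^{-2(n+k)}$ is integrable on the part of $M$ near $p$. Here
$dz=dz_1\wedge\dots\wedge dz_n$.
\end{lem}

\begin{proof}
Let $\zeta$ be a cutoff function supported in the chart and equal to $1$ near
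$p$. Apply Theorem~\ref{thm:L2} with $\phi=(n+k)\zeta\log|z|^2$ and
$\beta=\dbar(\zeta P\,dz^m)$, and put $s=\zeta P\,dz^m-v$.
\end{proof}

If $p\in M$, then $s$ and $P\,dz^m$ have the same $k$-jet at $p$. Taking
$P=1,z_1,\dots,z_n$ gives sections $s_0,\dots,s_n$ such that $s_0(p)\neq0$ and
the $s_i/s_0$ are coordinates centered at $p$.

\begin{lem}\label{lem:sup}
Let $(X,\omega)$ be complete K\"ahler-Einstein and $s\in H_m(X,\omega^n)$. Then
\[
|s|^2(y)+\frac1m|\nabla s|^2(y)\leq\frac{C_n\|s\|^2}{\Vol B(y,m^{-1/2})}.
\]
\end{lem}

\begin{proof}
This is the usual estimate, cf.~\cite[Proposition 2.1]{DS1}. In the metric
$m\omega$ the Bochner formulas and the Einstein condition give
$\Delta|s|^2=|\nabla s|^2-n|s|^2$ and
$\Delta|\nabla s|^2\geq-(n+3)|\nabla s|^2$. Integrating the first against a cutoff
bounds $\int_{B(y,1/2)}|\nabla s|^2$ by $C_n\int_{B(y,1)}|s|^2$. Now apply the mean
value inequality for Ricci curvature bounded below~\cite{SC} to both functions.
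\end{proof}

Finally we collect what we need of the structure theory of noncollapsed Einstein
limits. The convergence on the regular set is as described in~\cite[\S2.1]{DS2}.

\begin{thm}[\cite{An,CC,CN}]\label{thm:limit}
Let $(X_j,\omega_j,x_j)$ be complete K\"ahler-Einstein manifolds of dimension $n$
with $\inf_j\Vol B(x_j,1)>0$. A subsequence converges in the pointed
Gromov-Hausdorff sense to a complete, locally compact length space $Z$, and the
following hold.
\begin{enumerate}
\item[(a)] The set $\Reg$ of points with a Euclidean tangent cone is open, dense
and connected, and is a K\"ahler-Einstein manifold $(\Reg,g,J)$. There are
embeddings $\chi_j$ into $X_j$ of open sets exhausting $\Reg$, such that
$\chi_j(z)\to z$ locally uniformly, and $\chi_j^*g_j\to g$, $\chi_j^*J_j\to J$ in
$C^\infty_{loc}(\Reg)$.
\item[(b)] The set $\Sigma=Z\setminus\Reg$ has Hausdorff dimension at most
$2n-4$. Volumes of balls converge, so $Z$ satisfies the Bishop-Gromov inequality.
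\item[(c)] Every tangent cone of $Z$ is a metric cone. Statements {\rm(a)} and
{\rm(b)} also hold for the convergence of the rescalings of $Z$ to the cone, the
regular part of the cone being Ricci-flat K\"ahler.
\end{enumerate}
\end{thm}

\section{The K\"ahler-Einstein metric}\label{sec:metric}

In this section and the next, $M$ is noncompact, $\rho$ is a smooth
plurisubharmonic exhaustion function, $\Omega$ is a subsolution and
$\theta=-\Ric(\Omega)$. Fix $x_0\in M$.

\begin{thm}\label{thm:sublevel}
Let $c>\rho(x_0)$. The component $N$ of $\{\rho<c\}$ containing $x_0$ has a
complete K\"ahler-Einstein metric.
\end{thm}

The usual starting metric $\theta-dd^c\log(c-\rho)$ may have unbounded curvature
where the Levi form degenerates. We therefore solve a Dirichlet problem on a
larger domain, adding a large semipositive form outside $N$.

\subsection{The approximate metrics}

Let $c'>c$ be a regular value of $\rho$, and let $N'$ be the component of
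$\{\rho<c'\}$ containing $N$. Put $f=\gamma(\rho)$, where $\gamma$ is smooth and
convex, vanishes on $(-\infty,c]$, is positive on $(c,\infty)$, and has
$\gamma(c')=1$. Then $f$ is plurisubharmonic. For $T\geq2$ let
\[
\theta_T=\theta+T\,dd^c(f^2)\geq\theta+2T\sqrt{-1}\,\partial f\wedge\dbar f .
\]
By Theorem~\ref{thm:dirichlet} there is a K\"ahler metric
$\omega=\omega_T=\theta_T+dd^cu$ on $\overline{N'}$ with
\begin{equation}\label{eq:MA}
\omega^n=e^u\Omega,\qquad u|_{\partial N'}=0 .
\end{equation}
It satisfies $\Ric(\omega)=-\omega+T\,dd^c(f^2)\geq-\omega$, with equality on $N$,
and
\begin{equation}\label{eq:lapu}
\Delta u\leq n-\tr_\omega\theta-2T|\partial f|^2 .
\end{equation}
Until the end of Section~\ref{sec:exist}, norms, balls and distances refer to
$\omega_T$, and all constants are independent of $T$.

\begin{lem}\label{lem:est}
\begin{enumerate}
\item[(i)] We have $0\leq u\leq C\log T$. On each compact subset of $N$, $u$ is
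bounded independently of $T$.
\item[(ii)] On $\partial N'$ we have $|\nabla u|+|\nabla f|\leq CT^{(n+1)/2}$.
\item[(iii)] With $\delta(x)=\min(1,\dist(x,\partial N'))$ we have
$\tr_\omega\theta\leq C\delta^{-2}e^{Au}$ on $N'$, for some constant $A$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $\Omega\leq\theta_T^n\leq CT^n\Omega$, the first claim is the maximum
principle for \eqref{eq:MA}. For the second, apply Lemma~\ref{lem:schwarz} to
$\omega^n$ on coordinate balls in $N$.

(ii) Solve $\tr_\theta dd^ch=-1$ on $N'$ with $h|_{\partial N'}=0$. Since
$\tr_\theta dd^cu\geq-CT$, we have $0\leq u\leq CTh$. Near the boundary write
$u=v(\rho-c')$. Then $|v|\leq CT$ on $\partial N'$. At a boundary point,
$\partial u=v\,\partial\rho$, and $dd^cu=v\,dd^c\rho$ on $\ker\partial\rho$. Hence
$\omega\leq CT\theta$ on $\ker\partial\rho$. Also $\omega^n=\Omega$ there, so
\[
|\partial\rho|^2=\frac{n\sqrt{-1}\,\partial\rho\wedge\dbar\rho\wedge\omega^{n-1}}
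{\omega^n}\leq CT^{n-1}.
\]

(iii) Let $\tau=\tr_\omega\theta$, and let $A-1\geq0$ be an upper bound for the
bisectional curvature of $\theta$ on $\overline{N'}$. The Chern-Lu inequality
$\Delta\log\tau\geq-1-(A-1)\tau$ and \eqref{eq:lapu} give
$\Delta(\log\tau-Au)\geq\tau-C$. Fix $x$, put $\delta=\delta(x)$, and let
$\zeta=1-\dist(x,\cdot)^2/\delta^2$ on $B(x,\delta)$. By Laplacian comparison
$\Delta\log\zeta\geq-C\delta^{-2}\zeta^{-2}$. At a maximum point of
$\log\tau-Au+2\log\zeta$ we therefore have $\tau\zeta^2\leq C\delta^{-2}$. As
$u\geq0$, it follows that $\tau(x)e^{-Au(x)}\leq C\delta^{-2}$.
\end{proof}

\subsection{Existence on sublevel sets}\label{sec:exist}

Put $d=\dist(x_0,\cdot)$, $R=\dist(x_0,\partial N')$ and $R_1=\min(R,1)$. Fix a
$\theta$-ball $U_0\Subset N$ centered at $x_0$. By Lemma~\ref{lem:est},
$\theta\leq CR_1^{-2}\omega$ on $U_0\cap B(x_0,R_1/2)$. Hence there is a constant
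$a>0$ such that
\begin{equation}\label{eq:smallball}
B(x_0,aR_1)\subset U_0 .
\end{equation}

\begin{lem}\label{lem:barrier}
There is a constant $\Lambda\geq1$ such that the following holds with
$\kappa=\Lambda/R_1$. Let $0<r\leq R$ and $0\leq\epsilon\leq e^{-\kappa r}$.
Suppose $w$ is smooth on $\{d\leq r\}$, satisfies $\Delta w\leq nw$, is at least
$1$ at points of $U_0$, and is at least $\epsilon$ on $\{d=r\}$. Then
\[
w\geq e^{-\kappa d}-e^{-\kappa r}+\epsilon\quad\text{on }\{d\leq r\}.
\]
\end{lem}

\begin{proof}
Call the right side $b$; then $b\leq e^{-\kappa d}\leq1$. Where $aR_1\leq d<r$,
Laplacian comparison gives $\Delta d\leq C/R_1$. So for $\Lambda$ large we have
there
\[
\Delta b\geq\Bigl(\frac{\kappa^2}2-\frac{C\kappa}{R_1}\Bigr)e^{-\kappa d}
\geq(n+1)e^{-\kappa d}>nb .
\]
By \eqref{eq:smallball} and the hypotheses, a negative minimum of $w-b$ would lie
in this region. At such a point $0\leq\Delta(w-b)<n(w-b)<0$, which is absurd.
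\end{proof}

\begin{prop}\label{prop:confine}
We have $R\to\infty$ as $T\to\infty$. For every $r>0$ there is a compact subset
of $N$ which contains $B(x_0,r)$ for all large $T$.
\end{prop}

\begin{proof}
Let $\ell=1+\max u$ and $\lambda=\sqrt{T/(2\ell)}$. By Lemma~\ref{lem:est}(i),
$\lambda\geq C^{-1}\sqrt{T/\log T}$. Consider
\[
w=\sqrt{1+u}\;e^{-\lambda f}.
\]
Using $\Delta f\geq0$ and then \eqref{eq:lapu}, we find
\begin{align*}
\frac{\Delta w}{w}
&=\frac{\Delta u}{2(1+u)}-\frac{|\partial u|^2}{2(1+u)^2}-\lambda\Delta f
+\Bigl|\frac{\partial u}{2(1+u)}-\lambda\,\partial f\Bigr|^2\\
&\leq\frac{\Delta u}{2(1+u)}+2\lambda^2|\partial f|^2
\leq\frac n2+\Bigl(2\lambda^2-\frac T\ell\Bigr)|\partial f|^2=\frac n2 .
\end{align*}
Moreover $w\geq1$ on $N$, and $w\geq e^{-\lambda}$ on $\overline{N'}$ with
equality on $\partial N'$.

Suppose first that $e^{-\lambda}\leq e^{-\kappa R}$. Apply
Lemma~\ref{lem:barrier} with $r=R$ and $\epsilon=e^{-\lambda}$. Equality holds in
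its conclusion at a point $y\in\partial N'$ nearest to $x_0$. Differentiating
along a minimizing geodesic from $x_0$ to $y$ gives
$|\nabla w|(y)\geq\kappa e^{-\kappa R}\geq e^{-\kappa R}$. On the other hand
Lemma~\ref{lem:est}(ii) gives $|\nabla w|(y)\leq CT^{n}e^{-\lambda}$. Thus
\[
\Lambda\max(R,1)=\kappa R\geq\lambda-C\log T .
\]
This also holds, trivially, if $e^{-\lambda}>e^{-\kappa R}$. Hence $R\to\infty$.

Now fix $r$ and take $T$ so large that $R\geq r+2$; then $\kappa=\Lambda$.
Lemma~\ref{lem:barrier}, with radius $r+2$ and $\epsilon=0$, bounds $w$ from below
on $\{d\leq r+1\}$ by a positive constant depending on $r$. On this set we
therefore have $\lambda f\leq\frac12\log\ell+C(r)$, so that $f\to0$ uniformly. Put
\[
\nu=\inf_{U_0}(c-\rho)>0,\qquad
2\eta=\nu\bigl(e^{-\Lambda r}-e^{-\Lambda(r+1)}\bigr).
\]
For large $T$ the superharmonic function $(c+\eta-\rho)/\nu$ is then nonnegative
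on $\{d\leq r+1\}$, and it is at least $1$ on $U_0$. Applying
Lemma~\ref{lem:barrier} to it, with radius $r+1$ and $\epsilon=0$, we get
$\rho\leq c-\eta$ on $B(x_0,r)$. This ball is connected, so it lies in the compact
set $N\cap\{\rho\leq c-\eta\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sublevel}]
Let $Q\Subset N$ be a connected, smoothly bounded open set containing $x_0$. On
$Q\cap B(x_0,R-1)$, Lemma~\ref{lem:est} bounds $u$ and $\tr_\omega\theta$.
Together with \eqref{eq:MA} this gives $C_Q^{-1}\theta\leq\omega_T\leq C_Q\theta$
on that set. Points of $Q$ are joined to $x_0$ within $Q$ by paths of bounded
$\theta$-length. Since $R\to\infty$, these paths cannot leave $B(x_0,R-1)$ when
$T$ is large. So the estimates hold on all of $Q$.

A subsequence of the $\omega_T$ therefore converges in $C^\infty_{loc}(N)$ to a
K\"ahler-Einstein metric $\omega_N$. A path from $x_0$ of $\omega_N$-length less
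than $r$ has $\omega_T$-length less than $r$ for large $T$ in the subsequence. By
Proposition~\ref{prop:confine} it lies in a compact subset of $N$ depending only
on $r$. Hence $\omega_N$ is complete.
\end{proof}

\subsection{The limit metric}

For large integers $j$ let $M_j$ be the component of $\{\rho<j\}$ containing
$x_0$, and let $\omega_j$ be its complete K\"ahler-Einstein metric. A subscript
$j$ will refer to this metric. The $M_j$ exhaust $M$, and by
Lemma~\ref{lem:schwarz}
\begin{equation}\label{eq:mono}
\omega_j^n\geq\omega_{j+1}^n\geq\Omega\quad\text{on }M_j .
\end{equation}
We have no curvature bound for $\theta$ on $M$, so the Chern-Lu inequality gives
no uniform estimate. We use pluricanonical forms instead.

\begin{prop}\label{prop:local}
The metrics $\omega_j$ converge in $C^\infty_{loc}(M)$ to a K\"ahler-Einstein
metric $\omega$, and $\omega^n\leq\omega_j^n$ on $M_j$.
\end{prop}

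\begin{proof}
Write $\omega_j^n=e^{u_j}\Omega$, so that $\omega_j=\theta+dd^cu_j$. By
\eqref{eq:mono} the $u_j$ are nonnegative and decreasing. It therefore suffices
to show that the $\omega_j$ are uniformly equivalent to a fixed metric near each
$x\in M$.

By Lemma~\ref{lem:jets} there are $s_0,\dots,s_n\in H_m(M,\Omega)$ such that
$z_i=s_i/s_0$ are coordinates centered at $x$. After scaling we may assume that
they identify a neighborhood $U\Subset M$ of $x$ with $\{|z|<3\}$, and that
$s_0\neq0$ on $\overline U$. Put $\beta=dd^c|z|^2$ and $V_j(y)=\Vol_jB_j(y,1)$.
Below, $j$ is large, and the constants $c,C>0$ are independent of $j$ and $y$.

On $U$ the potential $\log(\omega_j^n/\beta^n)$ of $\omega_j$ is uniformly
bounded. Hence $|s_0|_j\geq c$ and $|s_i|_j\leq C$ there. By \eqref{eq:normmono}
and \eqref{eq:mono} the norms $\|s_i\|_j$ are bounded. Lemma~\ref{lem:sup} now
gives $|dz_i|_j^2\leq C/V_j$ on $U$. Since the volume forms are comparable,
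\begin{equation}\label{eq:equiv}
cV_j\,\beta\leq\omega_j\leq CV_j^{1-n}\beta\quad\text{on }U .
\end{equation}
It remains to bound $V=V_j(y)$ from below for $|z(y)|<1$.

By the Bishop-Gromov inequality, $V\leq C$, and $V_j\geq cV$ on $B_j(y,1)$. So
\eqref{eq:equiv} shows that $B_j(y,1)$ contains the Euclidean ball about $y$ of
radius $r=cV^{(n-1)/2}$, where we may assume $r\leq1/2$. For a unit vector
$e\in\C^n$, write the restriction of $\omega_j$ to the disk $\{y+te:|t|<2\}$ as
$q_e(t)\sqrt{-1}\,dt\wedge d\bar t$. As the potential is bounded, the integral of
$q_e$ over $|t|<1$ is at most $C$. The $\omega_j$-length $L(e)$ of the segment
$\{y+te:r\leq t\leq1\}$ satisfies
\[
L(e)^2=\Bigl(\int_r^1\sqrt{2q_e(t)}\,dt\Bigr)^2
\leq2\log\frac1r\int_r^1q_e(t)\,t\,dt .
\]
Averaging first over the circles $\{e^{\sqrt{-1}\varphi}e\}$, we see that the mean
of $L(e)^2$ over the unit sphere is at most $C\log(1/r)$. Thus
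$L(e)\leq L_0:=C\sqrt{\log(1/r)}$ for at least half of all directions $e$. The
corresponding unit segments from $y$ fill a set of $\omega_j$-volume at least $c$,
and this set lies in $B_j(y,2+L_0)$. The Bishop-Gromov inequality gives
$c\leq Ce^{CL_0}V$, that is,
\[
\log\frac1V\leq C+C\Bigl(C+\frac{n-1}2\log\frac1V\Bigr)^{1/2}.
\]
This bounds $V$ from below.
\end{proof}

\section{Completeness}\label{sec:complete}

\subsection{The limit space}

By Proposition~\ref{prop:local} the volumes $\Vol_jB_j(x_0,1)$ are bounded below.
Pass to a subsequence so that $(M_j,\omega_j,x_0)$ converges to
$Z=\Reg\sqcup\Sigma$ as in Theorem~\ref{thm:limit}.

For a further subsequence, the inclusions into $M_j$ of compact subsets of $M$
converge to a map $\iota:M\to Z$, by the Arzel\`a-Ascoli theorem. Since
$\omega_j\to\omega$ smoothly on compact sets, $\iota$ is injective and takes small
balls isometrically onto balls. It is thus a Riemannian isometry onto an open
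subset of $\Reg$. The maps $\chi_j\circ\iota$ converge to the identity locally
uniformly. They pull $g_j$ back to metrics which converge smoothly, so they
converge smoothly too. Hence $\iota$ is holomorphic.

We identify $M$ with this open subset of $\Reg$, and write $\omega$ also for the
K\"ahler form of $\Reg$. Then $\chi_j\to\mathrm{id}$ in $C^\infty_{loc}(M)$, and
$\dist_j(x,y)\to\dist_Z(x,y)$ for $x,y\in M$. Our aim is to show that $M=Z$.

Put $H_m=H_m(M,\omega^n)$. Since $\omega^n\leq\omega_j^n$, every $s\in H_m$
satisfies $\|s\|_j\leq\|s\|$. By Lemma~\ref{lem:sup} and the Bishop-Gromov
inequality,
\begin{equation}\label{eq:lip}
|s|_j^2+\frac1m|\nabla s|_j^2\leq C(r)\,m^n\|s\|^2\quad\text{on }B_j(x_0,r).
\end{equation}

\begin{lem}\label{lem:extend}
Every $s\in H_m$ extends to a holomorphic section $\tilde s$ on $\Reg$, and
$\chi_j^*s\to\tilde s$ in $C^\infty_{loc}(\Reg)$. The set $\Reg\setminus M$ has
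measure zero.
\end{lem}

\begin{proof}
The tensors $\chi_j^*s$ are holomorphic for $\chi_j^*J$, and they are locally
bounded by \eqref{eq:lip}. By elliptic estimates every subsequence has a further
subsequence converging smoothly to a holomorphic section $\tilde s$ of
$\K_\Reg^m$. We have $\tilde s=s$ on $M$. As $\Reg$ is connected, this determines
$\tilde s$, so the whole sequence converges. By Fatou's lemma
\[
\int_\Reg|\tilde s|^2\omega^n\leq\liminf_j\|s\|_j^2\leq\int_M|s|^2\omega^n .
\]
Thus $\tilde s$ vanishes almost everywhere on $\Reg\setminus M$.
Lemma~\ref{lem:jets} provides some $s\neq0$, and the zero set of its extension
has measure zero.
\end{proof}

\subsection{Regular points}

\begin{prop}\label{prop:reg}
$M=\Reg$.
\end{prop}

\begin{proof}
Let $z$ be coordinates centered at $p\in\Reg$. Apply Lemma~\ref{lem:jets} to
$M\subset\Reg$ with $k=1$ and $P=1,z_1,\dots,z_n$, obtaining
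$s_0,\dots,s_n\in H_m$. Because $\Reg\setminus M$ has measure zero, the
integrability condition forces $\tilde s_i$ to have the prescribed $1$-jet at
$p$. So $\tilde F=(\tilde s_1/\tilde s_0,\dots,\tilde s_n/\tilde s_0)$ is a chart
centered at $p$. Let $G:B\to\Reg$ be its inverse on a small ball $B\subset\C^n$
about $0$.

The map $F=(s_1/s_0,\dots,s_n/s_0)$ is holomorphic on $M\setminus\{s_0=0\}$, and
$F\circ\chi_j\to\tilde F$ smoothly near $p$. If $B$ is small enough, then for
large $j$ the map $F\circ\chi_j$ has an inverse on $B$, and these inverses
converge uniformly to $G$. Put
\[
G_j=\chi_j\circ(F\circ\chi_j)^{-1}:B\longrightarrow M_j\subset M .
\]
This map is holomorphic, being a local inverse of $F$.

Since $M$ is dense in $\Reg$, there is $t\in B$ with $y=G(t)\in M$. Near $y$ we
have $\chi_j\to\mathrm{id}$, so $G_j(t)\to y$. Also $F=\tilde F$ is injective near
$y$. Hence, for large $j$, $G_j=G$ in a neighborhood of $t$. Both are holomorphic
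maps from $B$ to $\Reg$, so they agree on all of $B$. Therefore
$p=G(0)=G_j(0)\in M$.
\end{proof}

\subsection{Singular points}

We now know that $M=Z\setminus\Sigma$ is dense in $Z$. By \eqref{eq:lip}, for
$s\in H_m$ the function $|s|$ extends to a locally Lipschitz function on $Z$.

\begin{lem}[cf.~\cite{DS1,DS2}]\label{lem:peak}
If $p\neq q$ are points of $Z$, there are $m$ and $s\in H_m$ with
$|s|(p)>|s|(q)$.
\end{lem}

\begin{proof}
Choose integers $m_i\to\infty$ such that $(Z,m_i\omega,p)$ converges to a tangent
cone $\Cone$, with radial function $r$. The regular part $\Cone^\circ$ has
K\"ahler form $dd^c(r^2/2)$. This is the curvature of the trivial line bundle
$\mathbf L$ with a holomorphic frame $\sigma$ of norm $|\sigma|^2=e^{-r^2/2}$.

The curvature of $\K_M^{m_i}$ is $m_i\omega$, which converges smoothly to
$dd^c(r^2/2)$. After passing to a subsequence and changing gauge, these Hermitian
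line bundles with their connections therefore converge on compact subsets of
$\Cone^\circ$ to $\mathbf L\otimes\mathbf P$, where $\mathbf P$ is a flat unitary
line bundle. Dilations of $\Cone^\circ$ are holomorphic and homotopic to the
identity. So replacing $m_i$ by $km_i$ leaves $\Cone$ and $\mathbf L$ unchanged
and replaces $\mathbf P$ by $\mathbf P^k$. In the compact group
$\operatorname{Hom}(\pi_1(\Cone^\circ),U(1))$ a sequence of positive powers of
$\mathbf P$ tends to the identity. By a diagonal argument we may thus assume that
$\mathbf P$ is trivial.

The section $\sigma$ is square integrable. The singular set of $\Cone$ has zero
$(2n-2)$-dimensional measure, and balls of radius $t$ in $\Cone$ have volume at
most $Ct^{2n}$. Hence there are cutoff functions
$\zeta_\nu\in C_c^\infty(\Cone^\circ)$ with $0\leq\zeta_\nu\leq1$,
$\zeta_\nu\to1$ almost everywhere, and $\int|\nabla\zeta_\nu|^2|\sigma|^2\to0$.
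Transplant $\zeta_\nu\sigma$ to $M$, letting $\nu=\nu(i)$ tend to infinity slowly.
This gives compactly supported smooth sections $\sigma_i$ of $\K_M^{m_i}$ whose
supports shrink to $p$. With $L^2$ norms taken in the metric $m_i\omega$, they
satisfy $\|\sigma_i\|\leq C$ and $\|\dbar\sigma_i\|\to0$.

Theorem~\ref{thm:L2}, with $\phi=0$, yields $s_i\in H_{m_i}$ with
$\|s_i-\sigma_i\|\to0$. By \eqref{eq:lip} the functions $|s_i|$ are uniformly
Lipschitz for $m_i\omega$ on a fixed ball of $Z$ containing $p$ and $q$. It
follows that $|s_i|\to|\sigma|$ locally uniformly on $\Cone$, so $|s_i|(p)\to1$.
The unit $m_i\omega$-ball about $q$ has volume bounded below, and the $L^2$ norm
of $s_i$ over it tends to $0$. So $|s_i|(q)\to0$.
\end{proof}

\begin{prop}\label{prop:sing}
$\Sigma$ is empty.
\end{prop}

\begin{proof}
Suppose $p\in\Sigma$, and let $p_j\in M_j$ converge to $p$. By
Lemma~\ref{lem:peak} there is $s_0\in H_{m_0}$ with $|s_0|(p)>0$. By
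\eqref{eq:lip} there is $r>0$ such that $|s_0|_j$ is bounded below on
$B_j(p_j,3r)$, uniformly for large $j$. Let $W\subset Z$ be the closed ball of
radius $r$ about $p$, and $S$ the sphere of radius $r$. Let $\mathcal A$ be the
space of Lipschitz functions on $W$ which are holomorphic on $M\cap B(p,r)$.

For $s\in H_m$ the function $h=s^{m_0}/s_0^m$ has uniformly bounded gradient on
the balls $B_j(p_j,3r)$, by \eqref{eq:lip}. So it defines an element of
$\mathcal A$. These functions separate the points of $W$. Indeed, let $x\neq y$,
say with $|s_0|(x)\leq|s_0|(y)$. Choosing $s$ with $|s|(x)>|s|(y)$ gives
$|h(x)|>|h(y)|$.

\smallskip
\emph{Claim. Let $Q\subset\Sigma\cap W$ be compact and $x\in W\setminus Q$. Every
$G\in\mathcal A^{n-1}$ is a uniform limit of maps $G'\in\mathcal A^{n-1}$ with
$G'(x)\notin G'(Q)$.}
\smallskip

To see this, choose $h_1,\dots,h_N\in\mathcal A$ which vanish at $x$ and have no
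common zero on $Q$. Put $G'=G+\sum a_ih_i$ with $a_i\in\C^{n-1}$. If
$G'(q)=G'(x)$ for some $q\in Q$, and $h_i(q)\neq0$, then
\[
a_i=h_i(q)^{-1}\Bigl(G(x)-G(q)-\sum_{k\neq i}a_kh_k(q)\Bigr).
\]
With the other $a_k$ fixed, the right side is a locally Lipschitz function of
$q$. Since $\Sigma$ has zero $(2n-2)$-dimensional measure, its values form a null
set in $\C^{n-1}$. By Fubini's theorem almost every $(a_1,\dots,a_N)$ works, which
proves the claim.

By the claim there is $G\in\mathcal A^{n-1}$ with $G(p)\notin G(\Sigma\cap S)$.
For small $\eta>0$ the set
\[
L=\{y\in S:|G(y)-G(p)|\leq3\eta\}
\]
is then a compact subset of $M$. Let $x\in M\cap B(p,r)$ satisfy
$|G(x)-G(p)|<\eta$. Use the claim again to find $G'$ with $|G'-G|<\eta$ on $W$ and
$G'(x)\notin G'(\Sigma\cap W)$. The fiber
\[
Y=\{y\in W:G'(y)=G'(x)\}
\]
is a compact subset of $M$, and $Y\cap S\subset L$. The set $Y\setminus S$ is
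analytic and is cut out by $n-1$ equations, so it has positive dimension at each
of its points.

For $\epsilon>0$ the function $\rho-\epsilon\log|s_0|^2$ is strictly
plurisubharmonic near $Y$, because $-dd^c\log|s_0|^2=m_0\omega$. Its maximum on
$Y$ is therefore attained on $Y\cap S$. Letting $\epsilon\to0$ gives
$\rho(x)\leq\max_L\rho$.

Thus $\rho$ is bounded above on the part of $M$ near $p$. But $M$ is dense in $Z$,
and the sublevel sets of $\rho$ are compact. So $p\in M$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After scaling, (i) implies (ii). If (ii) holds, then $\Omega=\alpha^n$ has
$\theta\geq\alpha$, so (iii) holds. Assume (iii). For compact $M$ we
apply~\cite{Au,Y1}. Otherwise Propositions~\ref{prop:reg} and~\ref{prop:sing}
show that $\iota$ is a bijective local isometry from $(M,\omega)$ onto the
complete length space $Z$. Hence the K\"ahler-Einstein metric $\omega$ is
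complete. Uniqueness is contained in Lemma~\ref{lem:schwarz}.
\end{proof}

\section{Examples}

\subsection{Strictly pseudoconvex domains}

\begin{proof}[Proof of Corollary~\ref{cor:strict}]
Clearly (a) implies (b), and (b) implies (c). Assume (c). Enlarge $M$ slightly to
a strictly pseudoconvex domain $M''\supset\overline M$ with the same exceptional
set $E\subset M$. Let $\pi:M''\to Y$ be its Remmert reduction~\cite{Gr}, which
contracts $E$ to finitely many points.

By Hironaka's Chow lemma $\pi$ is dominated, locally over $Y$, by a projective
modification. So $E$ is a Moishezon space. On such a space a line bundle of
positive degree on every subvariety is ample~\cite{Mo}, \cite[Theorem 3.11]{Kol}.
Hence $\K_M|_E$ is ample. A line bundle which is ample on a fiber of a proper map
is relatively ample near that fiber~\cite[\S1]{Na}. Therefore $\K_M$ has a metric
$h$ of positive curvature near $E$.

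We finish as in~\cite{vC}. After shrinking the neighborhood of $E$, extend $h$
smoothly to $M''$. Let $\psi$ be the pull-back of a smooth strictly
plurisubharmonic function on the Stein space $Y$. It is plurisubharmonic, and
strictly so off $E$. So $e^{-A\psi}h$ has positive curvature near $\overline M$
for large $A$, and Corollary~\ref{cor:domain} applies.
\end{proof}

\subsection{Seminegative bundles}

Let $\pi:\mathbf E\to N$ be a holomorphic vector bundle on a compact complex
manifold, with a Hermitian metric which is seminegative in the sense of
Griffiths. Then $|v|^2$ is plurisubharmonic on the total space. Negative bundles
were treated in~\cite[\S5.1]{vC}.

\begin{cor}
The disk bundle $\{|v|<1\}\subset\mathbf E$ has a complete K\"ahler-Einstein
metric if and only if $\K_N\otimes(\det\mathbf E)^{-1}$ is ample.
\end{cor}

\begin{proof}
The canonical bundle of the total space is the pull-back of
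$\K_N\otimes(\det\mathbf E)^{-1}$. Necessity follows by restricting to the zero
section. Conversely, if this bundle has a metric with curvature $\alpha>0$, then
its pull-back has a metric with curvature $\pi^*\alpha+dd^c|v|^2>0$. The function
$-\log(1-|v|^2)$ is a plurisubharmonic exhaustion of the disk bundle, so
Corollary~\ref{cor:domain} applies.
\end{proof}

\subsection{Stein manifolds}\label{sec:stein}

By Corollary~\ref{cor:domain}, every Stein domain in a compact manifold with ample
canonical bundle has a complete K\"ahler-Einstein metric. The following was proved
in~\cite{Lee} for complete $\alpha$. It is remarked there that for incomplete
$\alpha$ the resulting Einstein metric may be incomplete.

\begin{cor}
Let $M$ be a Stein manifold with a K\"ahler metric $\alpha$, not necessarily
complete, of holomorphic sectional curvature at most $-1$. Then $M$ has a complete
K\"ahler-Einstein metric.
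\end{cor}

\begin{proof}
Exhaust $M$ by relatively compact Stein domains. As $\K_M$ is positive, they have
complete K\"ahler-Einstein metrics $\omega_j$. Royden's Schwarz lemma~\cite{Ro}
gives $\omega_j\geq c_n\alpha$, and the volume forms $\omega_j^n$ decrease. So the
$\omega_j$ are locally uniformly equivalent to $\alpha$, and they converge to a
K\"ahler-Einstein metric on $M$. This metric satisfies condition (ii) of
Theorem~\ref{thm:main}.
\end{proof}

\subsection{Affine varieties}

\begin{proof}[Proof of Corollary~\ref{cor:affine}]
Let $\sigma_i$ be sections defining the components of $D$, and let $dV$ be a
smooth volume form on $X$. Suppose $\mathbf B_+(K_X+D)\subset D$. Then there are
an ample $\mathbb Q$-divisor $A$, an integer $m\geq1$, and sections $t_k$ of
$m(K_X+D-A)$ with no common zero in $M$. Give $A$ a metric with curvature
$\omega_X>0$, and give the components of $D$ any smooth metrics. With the induced
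norms, the volume form
\[
\Omega_1=\Bigl(\sum_k|t_k|^2\Bigr)^{1/m}\frac{dV}{\prod_i|\sigma_i|^2}
\]
satisfies $-\Ric(\Omega_1)\geq\omega_X$ on $M$. Scale the metrics so that the
$|\sigma_i|$ are small. By the computation of Carlson and Griffiths~\cite{CG},
the form $\omega_P=\omega_X-\sum_idd^c\log(\log|\sigma_i|^2)^2$ is then positive,
and
\[
\omega_P^n\geq\frac{c\,dV}{\prod_i|\sigma_i|^2(\log|\sigma_i|^2)^2}.
\]
Hence $\epsilon\,\Omega_1/\prod_i(\log|\sigma_i|^2)^2$ is a subsolution for small
$\epsilon>0$, and Theorem~\ref{thm:main} applies.

Conversely, let $\omega$ be a complete K\"ahler-Einstein metric on $M$.
Lemma~\ref{lem:schwarz} on punctured polydisks gives
$\omega^n\leq C\,dV/\prod_i|\sigma_i|^2$. So each element of $H_m(M,\omega^n)$
extends to a section of $m(K_X+D)$. By Lemma~\ref{lem:jets}, at any $x\in M$ these
sections generate $k$-jets for all $m\geq C_xk$. Thus $K_X+D$ is big and its
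moving Seshadri constant at $x$ is positive. By~\cite[\S6]{ELMNP} this means that
$x\notin\mathbf B_+(K_X+D)$.
\end{proof}

\subsection{A locally pseudoconvex domain}\label{sec:counter}

We end by showing that local pseudoconvexity does not suffice in
Theorem~\ref{thm:main} or Corollary~\ref{cor:domain}. Let $X\subset\C P^3$ be the
Fermat quintic and $D\subset X$ a line. Then $\K_X$ is ample and $D^2=-3$. The
domain $M=X\setminus D$ is locally Stein in $X$, and it satisfies (iii).

Contracting $D$ gives an orbifold $Y$ with one singular point, modeled on
$\C^2/\Z_3$. The divisor $K_Y$ pulls back to $K_X+\frac13D$, and is ample by
Nakai's criterion. So $Y$ has an orbifold K\"ahler-Einstein metric $\omega_Y$.

Suppose $\omega$ were a complete K\"ahler-Einstein metric on $M$. Then
$\phi=\log(\omega^2/\omega_Y^2)$ is nonnegative by Lemma~\ref{lem:schwarz}, and
$\omega=\omega_Y+dd^c\phi$. Plurisubharmonic functions extend across a point of
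$\C^2$, so $\phi$ is bounded. Its Monge-Amp\`ere measure then has no mass at the
singular point, and
\[
\int_Me^\phi\omega_Y^2=\int_Y(\omega_Y+dd^c\phi)^2=\int_Y\omega_Y^2 .
\]
Hence $\phi=0$ and $\omega=\omega_Y$, which is not complete on $M$.

\end{document}
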